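\documentclass[10pt,a4paper]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\proof}{\noindent \textbf{Proof. }}
\newcommand{\qed}{\hfill $\square$ \medskip}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\oB}{\overline{B}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\Large \noindent {\bf Sharpness of the pinning Threshold for Mean Curvature Flow \\ through random Obstacles}}

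\vspace{28pt}

\begin{small}
\noindent {\bf Abstract.} An interface in $\R^d$ moves by mean curvature and a constant force $F$ through a Poisson field of obstacles. We show that its pinning transition is sharp, in every dimension and for every intensity and strength of the obstacles. Below a critical force $F_c>0$ every initial set is pinned, and the penetration depth has exponential tails. Above $F_c$ a flat interface invades every depth with density at least of order $F-F_c$, and its leading edge advances at least like $t^{1/d}$. In particular, the same number $F_c$ is the yield threshold of every smooth macroscopic body. The proof uses the OSSS inequality in a medium of graded intensity, together with a conformal bending of barriers. The method also gives sharpness for driven domain walls in the random field Ising model. Whether the speed is positive for every $F>F_c$ is not decided here.
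\end{small}

\section*{Introduction}

An interface driven through a heterogeneous medium is expected to be at rest below a critical force and to propagate above it. For a semilinear approximation in periodic media this picture was justified by Dirr and Yip \cite{DY}. In general, however, ``rest'' and ``propagation'' have several meanings, each with its own threshold. Dondl and Scheutzow \cite{DS} constructed a dependent random medium in which an interface is neither pinned nor ballistic. Caffarelli and Monneau \cite{CM} showed that in dimension three a front driven by curvature and by a positive periodic force can develop fingers which outrun the rest of it. Consider the geometric law
\begin{equation} \label{e.law}
 \text{normal velocity} \ = \ F - f(x) - \text{mean curvature},
\end{equation}
where $F$ is constant and $f \ge 0$ is a random field of obstacles. The interface does not remain a graph, so there could be a whole interval of forces for which it reaches every depth, but only through fingers of vanishing density. The force needed to move it could also depend on its initial shape.

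In Bernoulli percolation an intermediate phase of the first kind is excluded by the theorem of Menshikov \cite{Men} and Aizenman and Barsky \cite{AB}, known as sharpness of the phase transition. Duminil-Copin, Raoufi and Tassion \cite{DRT} gave a flexible proof based on the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}. It has been adapted to Poisson models, see e.g.~\cite{LPY}, to attractive cellular automata by Hartarsky \cite{Har}, and to monotone absorbing particle systems by B\'erard, Dembin and Mar\^ech\'e \cite{BDM}. In these proofs an exploration is started from a random intermediate level. This is possible because the event under study is either a connection by a path or an evolution oriented in time. The motion \eqref{e.law} has neither property. It is cooperative, since two fingers together may invade a region which neither invades alone, and it moves back and forth in a frozen medium.

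\medskip
In materials science \eqref{e.law} describes dislocation lines ($d=2$) and domain walls ($d=3$) among impurities, and the critical force is the yield stress or the coercive field. For Poisson obstacles, Dirr, Dondl and Scheutzow \cite{DDS} proved pinning for small $F$ in every dimension. In the plane and for small intensity $\rho$, Courte, Dondl and Ortiz \cite{CDO} proved pinning for $F \le c \sqrt\rho$ and ballistic motion for $F \ge C \sqrt\rho$. Homogenization was obtained by Armstrong and Cardaliaguet \cite{AC} under a pointwise coercivity condition. Fischer and Ingmanns \cite{FI1} replaced this condition by an effective minimum speed, which they verified in the plane for small $\rho$ and $F \ge C\sqrt\rho$ \cite{FI2}. All these results leave open an interval of forces around the transition. A sharp transition was proved by Bodineau and Teixeira \cite{BT} for a discrete model of Lipschitz graphs. We know of no such result for \eqref{e.law}, and we refer to \cite[\S 2]{FI2} for a recent survey.

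\medskip
We work with the obstacle field of \cite{FI1,FI2}, namely $f(x) = \max_{y \in \omega} \varphi(|x-y|)$, where $\omega$ is a Poisson process. The dimension $d \ge 2$ and the intensity are arbitrary, and $\varphi$ need not be small. Let $E_t$ be the region occupied at time $t$, the initial region $E_0$ being cleared of obstacles. We prove that there is a deterministic $F_c > 0$ with the following properties.
\begin{itemize}\addtolength{\itemsep}{-0.2\baselineskip}
\item[i)] If $F<F_c$ then $\dist(x,E_0) \le r_* + C \log(1+|x|)$ for every open set $E_0$, every $t$ and every $x \in E_t$. The random variable $r_*$ does not depend on $E_0$ and has an exponential tail (Theorem \ref{t.pin}).
\item[ii)] If $F>F_c$ and $E_0$ is a half-space, then a cube of side $4$ placed at any depth is reached with probability at least $c \min\{F-F_c,1\}$, where $c$ does not depend on $F$ (Theorem \ref{t.sharp}, Corollary \ref{c.density}).
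\item[iii)] If $F>F_c$ and $E_0$ is a half-space, then at time $t$ the interface has reached the depth $c\,t^{1/d}$ within a distance $K t^{1/d}$ from the origin, with probability at least $1 - e^{-cK^{d-1}}$ (Theorem \ref{t.adv}).
\end{itemize}
On the macroscopic scale we obtain a yield criterion: a smooth bounded body stays at rest if $F<F_c$ and moves if $F>F_c$, whatever its shape (Corollary \ref{c.macro}).

The main step is to show that if the invaded density is small at some depth, then it decays exponentially after a small increase of the intensity. We explore the medium from the initial interface. This exploration reveals almost everything in a boundary layer, where the usual argument breaks down. We therefore let the intensity grow with the depth, as in the gradient percolation of \cite{SRG}. Translating the profile then acts as a change of parameter, with weight equal to the slope of the profile. We choose the slope proportional to the expected bound on the revealment, so that the boundary layer is paid for by the translation. The second ingredient is that M\"obius maps transform mean curvature without involving the rest of the second fundamental form. Flat barriers can thus be bent and glued into closed ones, with no information on their regularity or topology.

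We do not prove that the speed is positive for all $F>F_c$, i.e., the identity $F_*=F^*$ in the notation of \cite{FI2}, nor that bounded sets grow for ever. Our bound on the rate is iii). The first step uses little more than monotonicity, and in \S\ref{s.lattice} we apply it to the front propagation model of Ji and Robbins \cite{JR}.

\tableofcontents

\section{Flat initial interface} \label{s.flat}

Let $d \ge 2$ and $\rho>0$. Let $\varphi : [0,\infty) \to [0,\infty)$ be Lipschitz continuous with constant $L$, with $\varphi = 0$ in $[1,\infty)$ and $M = \max \varphi > 0$. For a locally finite set $\omega \subset \R^d$ we put
$$
 f_\omega(x) = \max_{y \in \omega} \varphi(|x-y|), \qquad f_\emptyset = 0 .
$$
Thus $0 \le f_\omega \le M$, and $f_\omega$ is $L$-Lipschitz and increases with $\omega$. We write $\PP_\mu$ for the law of a Poisson process $\omega$ with intensity function $\mu$, and $\PP = \PP_\rho$. Balls $B(x,r)$ are open, $B_r = B(0,r)$, and
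$$
 Q_x = x + [-2,2]^d , \qquad S_n = \{ x \in \R^d : x_d < -n \} \quad \text{for } n \in \R .
$$
Positive constants $c$, $C$ may depend on $d$, $\varphi$, $\rho$ and $F$.

\subsection{Stable sets}

For a function $\zeta$ of class $C^2$ with $\nabla\zeta \ne 0$ let $H[\zeta] = - \dv ( \nabla\zeta / |\nabla\zeta| )$. This is the mean curvature (sum of the principal curvatures) of the superlevel sets of $\zeta$, and it is positive for balls. We call $\zeta$ a \emph{test function for a set $U$ at $x \in U$} if $\zeta$ is of class $C^2$ near $x$, $\nabla\zeta(x) \neq 0$, and the restriction of $\zeta$ to $U$ has a local maximum at $x$. There are no test functions at interior points of $U$.

\begin{definition} Let $V \subset \R^d$ be open and $F \in \R$. A set $U$ is $(F,\omega)$-stable in $V$ if
\begin{equation} \label{e.stable}
 F - f_\omega(x) \le H[\zeta](x)
\end{equation}
for every $x \in U \cap V$ and every test function $\zeta$ for $U$ at $x$.
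\end{definition}

One should think of $U$ as a region which the interface cannot enter. We omit $V$ when $V = \R^d$, and we omit $(F,\omega)$ when it is clear from the context.

\begin{lemma} \label{l.A} Let $S$ and $V$ be open. There is a largest closed set which is disjoint from $S$ and stable in $V$. Its complement $A(S,V)$ increases with $S$, $V$ and $F$, decreases with $\omega$, and depends on $\omega$ only through the values of $f_\omega$ in $V \setminus S$. If $V_k \nearrow V$ then $A(S,V_k) \nearrow A(S,V)$.
\end{lemma}

\proof Let $U_k$ be closed and stable in $V$, and let $U$ be a closed set which contains all the limit points of all sequences $x_k \in U_k$. Let $x \in V$ be one of these limit points and let $\zeta$ be a test function for $U$ at $x$. After subtracting $|\cdot - x|^4$, the point $x$ is the only maximizer of $\zeta$ in $U \cap \oB(x,r)$ for some $r>0$. Along a subsequence, the maximizers of $\zeta$ in $U_k \cap \oB(x,r)$ then converge to $x$, and \eqref{e.stable} passes to the limit.

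This shows that the closure of a union of closed stable sets is stable, which gives the largest set. The monotonicity and the dependence on $\omega$ are clear from the definition. It also shows that the intersection of the complements of the sets $A(S,V_k)$ is stable in each $V_j$, hence in $V$. This gives the last assertion. \qed

We write $A(S) = A(S,\R^d)$. The limit argument above allows the obstacle fields to vary with $k$ and converge locally uniformly. So, for any set $Q$, the condition $A(S,V) \cap Q = \emptyset$ is closed with respect to $f_\omega$, and defines a measurable event.

\subsection{Evolution by forced mean curvature}

Let $F>0$ and let $E_0 \subset \R^d$ be open. We remove the obstacles which meet the initial set, that is, we put $\omega_0 = \{ y \in \omega : \dist(y,E_0) \ge 1 \}$. The evolution of $E_0$ is $E_t = \{ u(\cdot,t) > 0 \}$, where $u$ is the viscosity solution of
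\begin{equation} \label{e.ls}
 \partial_t u = |\nabla u| \, \big( F - f_{\omega_0} - H[u] \big) , \qquad u(x,0) = \min \{ 1, \dist(x, \R^d \setminus E_0) \} .
\end{equation}
We say that $E_0$ is \emph{expanding} if it is a union of balls with radii larger than $(d-1)/F$. The next lemma follows from the comparison principle, see Appendix \ref{a.visc}.

\begin{lemma} \label{l.flow} \begin{itemize}
\item[i)] A closed $(F,\omega_0)$-stable set which is disjoint from $E_0$ is disjoint from $E_t$ for every $t$.
\item[ii)] If $E_0$ is expanding then $E_t$ is non-decreasing in $t$ and $\bigcup_t E_t \supset A(E_0)$, where $A(E_0)$ is computed with the whole configuration $\omega$.
\end{itemize}
\end{lemma}

\subsection{Conformal changes of variable}

Stability survives a conformal map close to an isometry, at the price of a small decrease of the force. Set $C_0 = M + L + d$.

\begin{lemma} \label{l.conf} Let $0 \le F \le M+1$ and $\tau>0$. Let $\Phi$ be a M\"obius map, smooth in an open set $\Omega$, whose conformal factor is $\lambda$. Assume that
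\begin{equation} \label{e.conf}
 |x-y| \le |\Phi(x) - \Phi(y)| \le (1+\tau)|x-y| , \qquad |\nabla \log\lambda(x)| \le \tau \qquad \text{for } x,y \in \Omega .
\end{equation}
If $\omega, U, V \subset \Omega$ and $U$ is $(F,\omega)$-stable in $V$, then $\Phi(U)$ is $(F - C_0\tau, \Phi(\omega))$-stable in $\Phi(V)$.
\end{lemma}

\proof Let $\zeta$ be a test function for $\Phi(U)$ at $\Phi(x)$, with $x \in U \cap V$. Then $\zeta\circ\Phi$ is a test function for $U$ at $x$. Let $\nu = -\nabla(\zeta\circ\Phi)/|\nabla(\zeta\circ\Phi)|$. Computing the divergence of the unit field $\lambda^{-1}\nu$ in the metric $\lambda^2 |dx|^2$ we find
$$
 H[\zeta] \circ \Phi = \lambda^{-d} \, \dv(\lambda^{d-1}\nu) = \lambda^{-1} \big( H[\zeta\circ\Phi] + (d-1)\, \nu\cdot\nabla\log\lambda \big) .
$$
Since $1 \le \lambda \le 1+\tau$ and $|F - f_\omega| \le M+1$, this gives $H[\zeta](\Phi(x)) \ge F - f_\omega(x) - (M+d)\tau$. If $y \in \omega$ and $|x-y| \le 1$ then $|\Phi(x)-\Phi(y)|$ differs from $|x-y|$ by at most $\tau$. Hence $f_\omega(x) \le f_{\Phi(\omega)}(\Phi(x)) + L\tau$, and the lemma follows. \qed

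\subsection{Critical force and sharpness}

The order parameter is the probability that the invasion from a half-space reaches a cube at depth $n$:
$$
 \theta_n(F,\rho) = \PP_\rho \big( A(S_n) \cap Q_0 \neq \emptyset \big) , \qquad \theta(F,\rho) = \lim_{n\to\infty} \theta_n(F,\rho) .
$$
By Lemma \ref{l.A}, $\theta_n$ is non-increasing in $n$ and $\rho$ and non-decreasing in $F$. We define
\begin{equation} \label{e.Fc}
 F_c = \sup \{ F \in \R : \theta(F,\rho) = 0 \} .
\end{equation}

\begin{theorem} \label{t.sharp} We have $0 < F_c \le M$. Moreover:
\begin{itemize}
\item[i)] if $F<F_c$ then $\theta_n(F,\rho) \le C e^{-cn}$ for every $n \ge 0$;
\item[ii)] if $F>F_c$ then $\displaystyle \theta(F,\rho) \ge \min \Big\{ \frac12 , \frac{F-F_c}{18\, C_0} \Big\}$.
\end{itemize}
\end{theorem}

The proof is completed in \S\ref{s.pos}. Since a half-space is expanding, Lemma \ref{l.flow} and translation invariance turn ii) into the following statement on the evolution.

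\begin{corollary} \label{c.density} Let $F>F_c$ and $E_0 = \{ x_d<0 \}$. For every $x \in \R^d$, the probability that $E_t$ meets $Q_x$ for some $t$ is at least $\min\{ 1/2 , (F-F_c)/(18\,C_0) \}$.
\end{corollary}

\subsubsection{A variance estimate}

For $z \in \Z^d$ let $D_z = z + [-\frac12,\frac12)^d$.

\begin{lemma} \label{l.var} Let $\mu$ be a bounded intensity, $S$ an open set and $W$ a bounded open set. Let $P$ be the $\PP_\mu$-probability of the event $A(S,W) \cap Q_0 \ne \emptyset$. Let $\pi(x)$ be the probability that this event holds for $\omega$ and fails for $\omega \cup \{x\}$. Then
\begin{equation} \label{e.var}
 P(1-P) \le \sum_{z \in \Z^d} \PP_\mu \big( A(S) \cap Q_z \ne \emptyset \big) \int_{D_z} \pi \, \mu \, dx .
\end{equation}
\end{lemma}

\proof Let $I$ be the finite set of $z$ such that $D_z$ meets $W + \oB_1$. The event depends only on the independent variables $\omega \cap D_z$, $z \in I$. We reveal them one at a time. If $Z \subset I$ is the set of the indices already revealed, put
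$$
 V_Z = W \setminus \bigcup_{z \in I \setminus Z} \big( z + [-\tfrac32,\tfrac32]^d \big) .
$$
The revealed variables determine $f_\omega$ in the open set $V_Z$, hence they determine $A(S,V_Z)$. Starting from $Z = \emptyset$, we reveal the first $z \in I \setminus Z$, in a fixed order, such that $A(S,V_Z)$ meets $Q_z$. We stop when there is no such $z$.

When the algorithm stops, the complement of $A(S,V_Z)$ contains $Q_z$ for every $z \in I \setminus Z$. All the points of $W \setminus V_Z$ are therefore interior points of this complement, which is thus stable in the whole of $W$. It follows that $A(S,W) = A(S,V_Z)$, so the algorithm determines the event. Since $A(S,V_Z) \subset A(S)$ at every step, the index $z$ is revealed only if $A(S)$ meets $Q_z$. We conclude by the inequalities \eqref{e.osss} and \eqref{e.poinc} of Appendix \ref{a.var}. \qed

\subsubsection{Obstacles with graded intensity}

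In the next proposition the force is fixed and only the intensity changes.

\begin{proposition} \label{p.graded} Let $0<\eta \le 1/2$ and $r \ge 0$, and assume that $\theta_r(F,\rho) \le \eta$. Then, with $a = (r+2)/\eta$,
$$
 \theta_n(F, e^{9\eta}\rho) \le \eta \, 2^{-(n-r)/a} \qquad \text{for every } n \ge r .
$$
\end{proposition}

\proof {\bf I.} Define
$$
 w(y) = \begin{cases} 1 & y<r , \\ \eta\, 2^{-(y-r)/a} & y \ge r , \end{cases}
 \qquad\quad
 \psi(y) = \frac2a \int_{-2}^{y-1} w(y') \, dy' .
$$
The function $w$ is non-increasing and $\psi$ is increasing. Moreover $\psi(-1)=0$ and $\sup\psi = 2\eta + 2\eta/\log 2 < 5\eta$. For real numbers $n \le N$ and $s \ge 0$ we set
$$
 \mu_{n,s}(x) = \rho \, e^{s + \psi(n+x_d)} , \qquad p(n,N,s) = \PP_{\mu_{n,s}} \big( A(S_N) \cap Q_0 \ne \emptyset \big) .
$$
Thus $N$ locates the initial interface and $n$ locates the profile. A translation gives
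\begin{equation} \label{e.transl}
 \PP_{\mu_{n,s}} \big( A(S_N) \cap Q_z \ne \emptyset \big) = p(n+z_d, N+z_d, s) .
\end{equation}
Let $\eta_k = 2^{-k}\eta$, $s_0=0$ and $s_{k+1} = s_k + 2\eta_k$, so that $s_k < 4\eta$. We will show by induction on $k$ that
\begin{equation} \label{e.ind}
 p(n,N,s) \le \max \{ w(n), \eta_k \} \qquad \text{whenever } n \le N \text{ and } s \ge s_k .
\end{equation}
This is enough. Indeed $\mu_{n,4\eta} \le e^{9\eta}\rho$, and letting $k \to \infty$ we get $\theta_n(F,e^{9\eta}\rho) \le p(n,n,4\eta) \le w(n)$.

{\bf II.} Let $k=0$. For $n<r$ the bound is trivial, so let $n \ge r$. We have $A(S_N) \subset A(S_n)$. The set $A(S_n)$ depends only on the points of $\omega$ with $x_d > -n-1$, and in this region $\mu_{n,s} \ge \rho$. Hence $p(n,N,s) \le \theta_n(F,\rho) \le \eta$.

{\bf III.} Assume \eqref{e.ind} for some $k$, and let $n_k = r + ak$, so that $w(n_k) = \eta_k$. For $n \le n_k$ the right hand side of \eqref{e.ind} is the same for $k$ and $k+1$. Fix then $n>n_k$ and $N \ge n$. Put $T = \min\{ 1, (n-n_k)/a \}$ and, for $0 \le t \le T$,
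$$
 n(t) = n - aT + at , \qquad s(t) = s_k + 2\eta_k t , \qquad \mu_t = \mu_{n(t),s(t)} .
$$
The number $N$ is kept fixed, and $n(t) \le N$. If $x \in D_z$ then $x_d - 1 \le z_d$. So by the monotonicity of $w$, by \eqref{e.ind} and by \eqref{e.transl},
\begin{equation} \label{e.key}
 \partial_t \log\mu_t(x) = 2\, w(n(t)+x_d-1) + 2\eta_k \ \ge \ 2\, \PP_{\mu_t} \big( A(S_N) \cap Q_z \ne \emptyset \big) \qquad \text{for a.e. } x \in D_z .
\end{equation}
Let $W$ be a ball, and let $P(t)$ and $\pi_t$ be the quantities of Lemma \ref{l.var} for $S = S_N$ and $\mu = \mu_t$. Formula \eqref{e.russo} of Appendix \ref{a.var}, together with \eqref{e.key} and \eqref{e.var}, yields
\begin{equation} \label{e.ode}
 -P'(t) = \int \pi_t \, \partial_t\mu_t \, dx \ \ge \ 2 P(t) (1-P(t)) .
\end{equation}
Since $n(0) \ge n_k$, \eqref{e.ind} gives $P(0) \le \eta_k \le 1/2$. Thus $P \le 1/2$ and $P' \le -P$ in $[0,T]$, and
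$$
 P(T) \le \eta_k \, 2^{-T} = \max \{ w(n), \eta_{k+1} \} .
$$
As $W \nearrow \R^d$, $P(T)$ converges to $p(n,N,s(T))$ by Lemma \ref{l.A}. Finally $s(T) \le s_{k+1}$ and $p$ is non-increasing in $s$, so \eqref{e.ind} holds for $k+1$. \qed

\subsection{Positivity of the critical force} \label{s.pos}

Pinning at small forces goes back to \cite{DDS}, where radial pieces centred at the obstacles are assembled along a percolating Lipschitz surface. Our assumptions on the obstacles are slightly different, so we give a proof. By Proposition \ref{p.graded} it is enough to assemble such pieces on a single sphere.

\begin{lemma} \label{l.pos} We have $\theta(1/R,\rho) = 0$ for all sufficiently large $R$. \end{lemma}

\proof Choose $b \in \R^d$ and $r_0>0$ such that $\varphi(|x|) \ge M/2$ in $B(b,2r_0)$. Let $g : \R^d \to (0,\infty)$ be smooth, radial and strictly decreasing in $|y|$, with $g(y) = |y|^{-d}$ for $|y| \ge r_0$. Put $\ell = \log^2 R$ and $\Lambda = (2\ell)^{d+2}$.

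Let $x_i$ be the radial projections on $\partial B_R$ of the points of $\omega+b$ which are within distance $r_0$ from $\partial B_R$. Then $f_\omega \ge M/2$ in each $B(x_i,r_0)$. With $\PP_{\rho/2}$-probability at least $1 - CR^{d-1}e^{-c\ell^{d-1}}$, every point of $\partial B_R$ is within distance $\ell$ from some $x_i$. On this event set
$$
 \zeta_i(x) = |x| - R - \frac{\Lambda}{R}\, g(x-x_i) , \qquad U = \bigcup_i \, \{ \zeta_i \le 0 \} .
$$
We have $\oB_R \subset U \subset \oB_{R + C\Lambda/R}$. We claim that $U$ is $(1/R,\omega)$-stable for large $R$.

Let $\zeta$ be a test function for $U$ at $x \in \partial U$. Let $x_i$ be closest to $x$, and put $y = x - x_i$. Then $\zeta_i(x)=0$ and $|y| \le 2\ell$. We have
$$
 \nabla\zeta_i(x) = x/|x| + O(\Lambda/R) , \qquad 2\, x\cdot y = |x|^2 - R^2 + |y|^2 = O(\Lambda) .
$$
Hence $\nu = \nabla\zeta_i(x)/|\nabla\zeta_i(x)|$ satisfies $y\cdot\nu \to 0$ as $R\to\infty$, uniformly in $x$ and $\omega$. Since $\zeta$ is also a test function for the smooth set $\{ \zeta_i \le 0 \}$, we have $H[\zeta](x) \ge H[\zeta_i](x)$. Writing $\tr_\perp$ for the trace on $\nu^\perp$,
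$$
 |\nabla\zeta_i(x)| \, H[\zeta_i](x) \ge -\frac{d-1}{R} + \frac{\Lambda}{R} \, \tr_\perp D^2 g(y) .
$$
If $|y| \ge r_0$ then, for large $R$,
$$
 \tr_\perp D^2 g(y) = d\, |y|^{-d-2} \Big( 3 - (d+2) \frac{(y\cdot\nu)^2}{|y|^2} \Big) \ge \frac{2d}{\Lambda} ,
$$
and so $H[\zeta_i](x) \ge 1/R$. If $|y|<r_0$ then $H[\zeta_i](x) \ge -C\Lambda/R \ge 1/R - M/2 \ge 1/R - f_\omega(x)$. This proves the claim.

The set $U$ contains $Q_0$ and is disjoint from $S_{2R}$. Therefore $\theta_{2R}(1/R,\rho/2) \to 0$ as $R \to \infty$. We conclude by Proposition \ref{p.graded} with $\eta = (\log 2)/9$. \qed

\noindent {\bf Proof of Theorem \ref{t.sharp}.} Lemma \ref{l.pos} gives $F_c>0$. Let $F>M$, and let $U \neq \emptyset$ be closed and disjoint from $S_n$. Take $x_0$ with $\dist(x_0,U) > (d-1)/(F-M)$. The test function $-|x-x_0|$ violates \eqref{e.stable} at a point of $U$ nearest to $x_0$. Thus $\theta(F,\rho)=1$ for $F>M$, and $F_c \le M$.

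Now let $0 \le F \le M+1$. Lemma \ref{l.conf}, applied to $\Phi(x) = (1+\tau)x$, shows that
$$
 \theta_{(1+\tau)n}(F - C_0\tau, \rho) \le \theta_n(F, (1+\tau)^d\rho) .
$$
For $0<\eta \le 1/2$ the choice $(1+\tau)^d = e^{9\eta}$ gives $\tau \le 18\eta$. By Proposition \ref{p.graded} we deduce that
\begin{equation} \label{e.impl}
 \theta(F,\rho) < \eta \le 1/2 \quad \Longrightarrow \quad \theta_n(F - 18\,C_0\eta, \rho) \ \text{decays exponentially in } n .
\end{equation}
If $F<F_c$ we apply \eqref{e.impl} to a positive force in $(F,F_c)$, with $\eta$ small, and get i). If $F_c<F \le M+1$ then \eqref{e.impl} shows that $F - 18\,C_0\eta \le F_c$ whenever $\theta(F,\rho)<\eta \le 1/2$, which is ii). For larger $F$ we have seen that $\theta=1$. \qed

\section{General initial sets} \label{s.general}

The force $F_c$ was defined by means of half-spaces. Here we use the isotropy of the medium to show that it governs all shapes.

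\subsection{Flat barriers and closed barriers}

Let $\kappa \in (0,1)$ and let $e$ be a unit vector. A \emph{$\kappa$-flat barrier} in $B(x,R)$, with normal $e$, is a closed set $U \subset \oB(x,R)$ which is stable in $B(x,R)$ and satisfies
$$
 \{ y \in B(x,R) : (y-x)\cdot e \ge \kappa R \} \ \subset \ U \ \subset \ \{ y : (y-x)\cdot e \ge -\kappa R \} .
$$
Its existence is an increasing event which depends only on $\omega \cap B(x,R+1)$. The probability of this event does not depend on $x$ and $e$, and is denoted by $\beta(R,\kappa,F)$.

A ball $B(x,r)$ is \emph{protected} if there is a closed stable set $U$ with $\oB(x,r) \subset U \subset \oB(x,2r)$. Let $\gamma(r,F)$ be the probability that $B_r$ is not protected. For $r \ge 2\sqrt d$ a set protecting $B_r$ contains $Q_0$ and is disjoint from $S_{2r}$. Therefore
\begin{equation} \label{e.thga}
 \theta(F,\rho) \le \gamma(r,F) .
\end{equation}

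\begin{proposition} \label{p.glue} For every $\eps>0$ there exist $\alpha,\kappa \in (0,1)$, an integer $N$ and $R_0 \ge 1$ such that
$$
 \gamma(R/\alpha, F-\eps) \le N \big( 1 - \beta(R,\kappa,F) \big) \qquad \text{for } R \ge R_0 \text{ and } 0 \le F \le M+1 .
$$
\end{proposition}

\proof {\bf I.} We first fix the geometry at unit scale. Let $\tau = \eps/C_0$ and let $e$ be a unit vector. Let $\Psi$ be a M\"obius map which sends $\{ x_d \ge 0 \} \cup \{\infty\}$ onto $\oB(e/2,1/2)$, with $\Psi(0)=e$. After composing it with a dilation of the half-space, we may assume that its conformal factor at $0$ is $1+\tau/2$. Choose $\alpha$ so small that $\Psi$ is smooth in $\oB_{2\alpha}$, satisfies there the first condition in \eqref{e.conf}, and maps $\oB_\alpha$ into $B(e,1/2)$. Put
$$
 \Sigma_\kappa = \{ x : \alpha/2 \le |x| \le \alpha , \ x_d \ge -\kappa\alpha \} .
$$
The set $\Psi(\Sigma_0)$ is a compact subset of $\oB(e/2,1/2) \setminus \{e\}$, hence of $B_1$. So for small $h \in (0,1/2)$ the map $\Psi_h = \Psi + he$ still sends $\Sigma_0$ into $B_1$. For small $h$, moreover, the point $x^* = \Psi_h^{-1}(e) = \Psi^{-1}((1-h)e)$ satisfies $|x^*|<\alpha/2$ and $x^*_d>0$. We fix such an $h$, and then $\kappa$ so small that
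$$
 \Psi_h(\Sigma_\kappa) \subset B_1 , \qquad x_d^* > \kappa\alpha .
$$
The set $O = \Psi_h( \{ |x|<\alpha/2 , \ x_d>\kappa\alpha \} )$ is an open neighborhood of $e$. By compactness there are rotations $\mathcal{R}_1, \dots, \mathcal{R}_N$ such that the sets $\mathcal{R}_j O$ cover $\partial B_1$.

{\bf II.} Let $r = R/\alpha$ and $\Phi_j(x) = r\, \mathcal{R}_j \Psi_h(x/r)$. The logarithm of the conformal factor of $\Phi_j$ has gradient $O(1/r)$ in $\Omega = B_{2R}$, so \eqref{e.conf} holds for large $R$. The configuration $\omega_j = \Phi_j^{-1}(\omega) \cap B_{2R}$ is a Poisson process in $B_{2R}$ with intensity at least $\rho$. By a union bound, with probability at least $1 - N(1-\beta(R,\kappa,F))$ each $\omega_j$ admits a $\kappa$-flat barrier $U_j$ in $B_R$, with normal $e_d$ and force $F$. On this event define the compact set
$$
 U = \oB_r \cup \Phi_1(U_1) \cup \dots \cup \Phi_N(U_N) \ \subset \ \oB_{2r} .
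$$
Since $\Phi_j(U_j) \supset r\, \mathcal{R}_j O$, the ball $\oB_r$ lies in the interior of $U$.

Let $\zeta$ be a test function for $U$ at $x$. Then $x \notin \oB_r$, so $x = \Phi_j(y)$ for some $j$ and some $y \in U_j$. We have $y_d \ge -\kappa R$ and $y/r \notin \Sigma_\kappa$, which forces $|y|<R/2$. The function $\zeta$ is also a test function for $\Phi_j(U_j)$ at $x$, and $\Phi_j(\omega_j) \subset \omega$. Lemma \ref{l.conf} gives $F - \eps - f_\omega(x) \le H[\zeta](x)$. Thus $U$ protects $B_r$ at the force $F-\eps$. \qed

\subsection{Pinning below the critical force}

\begin{theorem} \label{t.pin} Let $0<F<F_c$. There is a random variable $r_*$ with $\PP(r_*>r) \le Ce^{-cr}$ such that, for every open set $E_0$,
$$
 \dist(x,E_0) \le r_* + C\log(1+|x|) \qquad \text{for every } t \ge 0 \text{ and } x \in E_t .
$$
\end{theorem}

\proof Choose $\eps>0$ with $F+\eps<F_c$, and take $\alpha$ and $\kappa$ from Proposition \ref{p.glue}. Cover the cap $\{ y \in B_R : y_d \ge \kappa R \}$ by at most $CR^d$ cubes $Q_x$ centred in the cap. If $A(S_{\kappa R})$, computed with force $F+\eps$, misses all these cubes, then $\oB_R \setminus A(S_{\kappa R})$ is a $\kappa$-flat barrier. Hence
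$$
 1 - \beta(R,\kappa,F+\eps) \le CR^d \, \theta_{2\kappa R}(F+\eps,\rho) .
$$
By Theorem \ref{t.sharp} and Proposition \ref{p.glue} we obtain $\gamma(r,F) \le Ce^{-c_1 r}$ for some $c_1>0$.

Let $C_1 = (d+1)/c_1$. Let $K$ be the least integer $K \ge \sqrt d$ such that $B(z,r)$ is protected for all $z \in \Z^d$ and all integers $r \ge K + C_1\log(1+|z|)$. Summing over $z$ and $r$ gives $\PP(K>k) \le Ce^{-c_1k}$.

Now let $x \in E_t$. Let $z \in \Z^d$ be nearest to $x$, let $r = \lceil K + C_1\log(1+|z|) \rceil$, and let $U$ protect $B(z,r)$, so that $x \in U$. Suppose that $\dist(z,E_0) \ge 2r+2$. Then $U$ is disjoint from $E_0$ and $f_{\omega_0} = f_\omega$ on $U$, which contradicts Lemma \ref{l.flow}. Therefore $\dist(x,E_0) \le 2r + 2 + \sqrt d$, and the theorem holds with $r_* = 2K + C$. \qed

\begin{remark} \normalfont The set $E_0$ may depend on $\omega$, and it may surround the region under consideration. The same proof applies if the obstacles which meet $E_0$ are not removed.
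\end{remark}

\subsection{Propagation above the critical force}

\begin{theorem} \label{t.adv} Let $F>F_c$ and $E_0 = \{ x_d<0 \}$. For all sufficiently large $t$ and all $K \ge 1$,
$$
 \PP \Big( \, E_t \text{ contains a point } x \text{ with } \ |x| \le K t^{1/d} \ \text{ and } \ x_d \ge c\, t^{1/d} \, \Big) \ \ge \ 1 - e^{-cK^{d-1}} .
$$
\end{theorem}

We will deduce the theorem from a local statement, Proposition \ref{p.adv}. The first step is deterministic: a monotone evolution must be almost at rest at some time of order $R^d$, and at that time it produces a stable set. The proof uses a dilation with variable radius, a device familiar from free boundary problems \cite{Caf}.

\begin{lemma} \label{l.slow} Let $E_0$ be expanding and $U_t = \R^d \setminus E_t$. Let $0<\delta<1$ and let $B$ be a ball of radius $R \ge 1$. There exist a time $t \le (4R/\delta)^d$ and a closed set $U$ which is $(F-(L+3)\delta,\omega)$-stable in $B$ and satisfies $U_t \subset U \subset U_t + \oB_\delta$.
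\end{lemma}

\proof The closed sets $U_t$ decrease with $t$. Call an integer $t \ge 1$ active if some point $y_t \in U_t \cap B$ does not belong to $U_{t+1} + \oB_\delta$. If $t<t'$ are active then $y_{t'} \in U_{t+1}$, so $|y_t - y_{t'}|>\delta$. There are thus at most $(1+2R/\delta)^d$ active times, and we can fix a positive integer $t \le (4R/\delta)^d$ which is not active.

For $s \ge 0$ let $\sigma(s) = \delta \, (1 - (1-s)_+^3)$. This function is of class $C^2$, with $0 \le \sigma' \le 3\delta$ and $\sigma = \delta$ in $[1,\infty)$. Define
$$
 U = \bigcup_{s \ge 0} \big( U_{t+s} + \sigma(s) \oB_1 \big) .
$$
By monotonicity the union can be restricted to $s \in [0,1]$. Hence $U$ is closed, and $U_t \subset U \subset U_t + \oB_\delta$.

Let $\zeta$ be a test function for $U$ at $x \in B$. Write $x = y + \sigma(s)v$ with $y \in U_{t+s}$ and $|v| \le 1$. We may assume $s>0$: if $s=0$ then $x \in U_t \cap B$, and since $t$ is not active we can take $s=1$ instead. The function $Z(y',s') = \zeta(y' + \sigma(s')v)$, restricted to the set $\{ (y',s') : y' \in U_{t+s'} \}$, has a local maximum at $(y,s)$. The indicator function of the evolution is a viscosity supersolution of \eqref{e.ls}, see Appendix \ref{a.visc}. Therefore
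$$
 3\delta\, |\nabla\zeta(x)| \ \ge \ \partial_s Z(y,s) \ \ge \ |\nabla\zeta(x)| \, \big( F - f_{\omega_0}(y) - H[\zeta](x) \big) .
$$
Since $f_{\omega_0}(y) \le f_\omega(x) + L\delta$, the lemma follows. \qed

\begin{proposition} \label{p.adv} Let $F>F_c$. There exist $\kappa \in (0,1)$ and $c, C>0$ such that the following holds for all sufficiently large $R$. Let $E_0$ be a deterministic expanding set. Let $B(x_j,R+1)$, $j=1,\dots,J$, be disjoint balls and $\nu_j$ unit vectors such that
\begin{equation} \label{e.below}
 E_0 \supset \{ y \in B(x_j,R+1) : (y-x_j)\cdot\nu_j < -\kappa R/2 \} .
\end{equation}
Then, with probability at least $1-e^{-cJ}$, at time $CR^d$ the evolution meets one of the caps
$$
 \{ y \in B(x_j,R) : (y-x_j)\cdot\nu_j \ge \kappa R \} , \qquad j=1,\dots,J .
$$
\end{proposition}

\proof Fix $F_c<F_1<F_2<\min\{F,M+1\}$ and apply Proposition \ref{p.glue} with $\eps = F_2-F_1$. By \eqref{e.Fc} and \eqref{e.thga}, for large $R$
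$$
 0 < \theta(F_1,\rho) \le \gamma(R/\alpha,F_1) \le N \big( 1 - \beta(R,\kappa,F_2) \big) .
$$
So $\beta(R,\kappa,F_2) \le e^{-c}$, with $c>0$ independent of $R$. Choose $\delta \in (0,1)$ with $F-(L+3)\delta \ge F_2$, and put $C = (4/\delta)^d$.

Suppose that at time $CR^d$ the evolution misses the $j$-th cap. Let $U$ be the set given by Lemma \ref{l.slow} for $B = B(x_j,R)$. It contains the cap, and it lies within distance $\delta$ from the complement of $E_0$. By \eqref{e.below}, if $\kappa R \ge 2$ then $U \cap \oB(x_j,R)$ is a $\kappa$-flat barrier at the force $F_2$. The events that such barriers exist are independent for different $j$. Hence all the caps are missed with probability at most $e^{-cJ}$. \qed

\noindent {\bf Proof of Theorem \ref{t.adv}.} Take $R = (t/C)^{1/d}$, with $C \ge 4^d$ as in Proposition \ref{p.adv}. The ball $B(0,Kt^{1/d})$ contains at least $cK^{d-1}$ disjoint balls of radius $R+1$ centred on $\{ x_d=0 \}$. We apply the proposition to these balls, with $\nu_j = e_d$. \qed

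\subsection{The macroscopic yield criterion}

Let $\Omega \ne \emptyset$ be a bounded open set of class $C^2$, and let $E_t$ be the evolution of $E_0 = \Omega/\eps$. The sets $\eps E_{t/\eps}$ start from $\Omega$ and move through obstacles of size $\eps$. Their total displacement is
$$
 \Delta_\eps = \sup \{ \dist(x,\Omega) : x \in \eps E_t , \ t \ge 0 \} .
$$

\begin{corollary} \label{c.macro} \begin{itemize}
\item[i)] If $0<F<F_c$ then, almost surely, $\Delta_\eps \le C\eps\,|\log\eps|$ for all sufficiently small $\eps$.
\item[ii)] If $F>F_c$ then $\limsup_{\eps\to0} \PP(\Delta_\eps<\delta) \le \exp(-c\,\delta^{1-d})$ for all sufficiently small $\delta$.
\end{itemize}
The constants may depend on $\Omega$.
\end{corollary}

\proof Assertion i) follows from Theorem \ref{t.pin}, since $|x| \le C/\eps + \dist(x,E_0)$.

For ii), note that $E_0$ is expanding for small $\eps$, by the interior ball condition. Take $\kappa$ from Proposition \ref{p.adv} and let $R = 2\delta/(\kappa\eps)$. For small $\delta$ there are at least $c\,\delta^{1-d}$ disjoint balls $B(x_j,3R)$ centred on $\partial E_0$. Let $\nu_j$ be the outer normal at $x_j$. If $\delta$ is small enough then, inside $B(x_j,3R)$, the set $E_0$ contains $\{ (y-x_j)\cdot\nu_j<-\kappa R/2 \}$ and is contained in $\{ (y-x_j)\cdot\nu_j<\kappa R/2 \}$. So \eqref{e.below} holds, and the caps have distance at least $\kappa R/2 = \delta/\eps$ from $E_0$. Since $R \to \infty$ as $\eps \to 0$, Proposition \ref{p.adv} applies. \qed

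\section{Generalizations}

The argument of \S\ref{s.flat} needs neither isotropy nor the specific form of the equation. We describe two other settings where it applies.

\subsection{Anisotropic obstacles}

Let $f_\omega(x) = \max_{y\in\omega} \varphi(x-y)$, where $\varphi : \R^d \to [0,\infty)$ is Lipschitz continuous, supported in $\oB_1$ and not identically zero. In \S\ref{s.flat} radial symmetry was used only in Lemma \ref{l.conf}, and that lemma was applied only to dilations. For dilations it remains true, because $|\varphi((1+\tau)v) - \varphi(v)| \le L\tau$ when $|v| \le 1$. Hence Theorem \ref{t.sharp} and Corollary \ref{c.density} hold for every direction of the half-space, with a critical force which may depend on the direction. The results of \S\ref{s.general} rely on rotations, and we do not claim them in this setting.

\subsection{Domain walls on the lattice} \label{s.lattice}

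Let $d \ge 2$ and $\sigma>0$, and let $\xi_x$, $x \in \Z^d$, be independent standard Gaussian variables. Let $\Gamma$ be a non-decreasing real function on the subsets of $\Z^d$ which depends only on finitely many sites. Given an external field $h \in \R$, a domain $A$ grows by adding any site $x$ which has a neighbor in $A$ and satisfies
$$
 \Gamma(A-x) + \sigma\xi_x + h > 0 .
$$
Let $A(S)$ be the set of all sites which can be reached in this way from $S$. If $\Gamma(A) = 2k-2d$, where $k$ is the number of neighbors of the origin in $A$, this is the motion of a domain wall in the random field Ising model at zero temperature, see \cite{JR,CR}. Fix a unit vector $e$, and put $S_n = \{ x \in \Z^d : x\cdot e<-n \}$ and $q_n(h) = \PP(0 \in A(S_n))$.

\begin{theorem} \label{t.lattice} There is $h_c = h_c(e) \in \R$ such that:
\begin{itemize}
\item[i)] if $h<h_c$ then $q_n(h)$ decays exponentially in $n$;
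\item[ii)] if $h>h_c$ then $\displaystyle q_n(h) \ge \frac{1}{2d+1} \min \Big\{ \frac12 , \frac{h-h_c}{9\sigma} \Big\}$ for every $n$.
\end{itemize}
\end{theorem}

\proof Let now $Q_z$ consist of $z$ and its neighbors, and let $\theta_n(h) = \PP(A(S_n) \cap Q_0 \ne \emptyset)$. Then $q_n \le \theta_n \le (2d+1)\,q_{n-1}$. Put $h_c = \sup\{ h : \lim_n \theta_n(h)=0 \}$. Since $\Gamma$ is bounded, comparison with subcritical and supercritical site percolation shows that $h_c$ is finite. As in the proof of Theorem \ref{t.sharp}, it suffices to check that $\theta_r(h) \le \eta \le 1/2$ implies the exponential decay of $\theta_n(h-9\sigma\eta)$.

We repeat the proof of Proposition \ref{p.graded}, with the same $w$ and $\psi$. In place of the intensity $\mu_{n,s}$ we use the external field $h - \sigma m(x)$, where $m(x) = s + \psi(n + x\cdot e)$. Formula \eqref{e.transl} holds with $z\cdot e$ instead of $z_d$. Step II is unchanged, because $A(S_n)$ does not depend on the fields in $S_n$, and $m \ge 0$ outside $S_n$. Inequality \eqref{e.key} becomes
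$$
 \partial_t m(z) \ge 2\, \PP(A(S_N) \cap Q_z \ne \emptyset) .
$$

It remains to obtain \eqref{e.ode}. Allow only the sites of a finite set $W$ to be added, and let $P$ be the probability that the resulting domain meets $Q_0$. These domains increase to $A(S_N)$ as $W \nearrow \Z^d$. We run the growth, and reveal $\xi_z$ when $z \in W \setminus S_N$ first has a neighbor in the domain. So $z$ is revealed only if $A(S_N)$ meets $Q_z$. Given all the other variables, the event has the form $\{ \xi_z > m(z)+b \}$ with $b \in [-\infty,\infty]$. The Gaussian distribution function $\mathcal{N}$ satisfies $\mathcal{N}(1-\mathcal{N}) \le \mathcal{N}'$, so the expected conditional variance of the indicator of the event is at most $-\partial P/\partial m(z)$. By \eqref{e.osss},
$$
 P(1-P) \le - \sum_{z \in W} \PP \big( A(S_N) \cap Q_z \ne \emptyset \big) \, \frac{\partial P}{\partial m(z)} \le -\frac12 \, P'(t) .
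$$
This is \eqref{e.ode}, and the rest of the argument is the same. \qed

\appendix

\section{Viscosity solutions and stable sets} \label{a.visc}

We use three standard facts on equation \eqref{e.ls}, whose forcing is bounded and Lipschitz continuous; see \cite{GGIS,BSS,Giga}.
\begin{itemize}
\item[a)] For a bounded Lipschitz initial datum there is a unique bounded continuous viscosity solution $u$. It lies below every bounded lower semi-continuous supersolution, and above every bounded upper semi-continuous subsolution, provided that it does so at $t=0$.
\item[b)] The indicator function of $\{ u>0 \}$ is a supersolution. A bounded increasing limit of lower semi-continuous supersolutions is a supersolution.
\item[c)] A closed set $U$ is $(F,\omega_0)$-stable if and only if the indicator function of its complement is a stationary supersolution. For test functions with non-zero gradient this is the definition. The other test functions impose no condition on a stationary function, since they can be assumed to have zero Hessian as well \cite{BG}.
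\end{itemize}

\noindent {\bf Proof of Lemma \ref{l.flow}.} Assertion i) follows from a) and c), by comparing $u$ with the indicator function of the complement of the stable set.

Let $E_0$ be expanding. Each point of $E_0$ lies in a closed ball contained in $E_0$ with radius at least $(d-1)/F$. On this ball $f_{\omega_0}=0$, so a small positive multiple of its indicator function is a stationary subsolution which lies below $u(\cdot,0)$. Hence $E_0 \subset E_t$ for every $t$. By b), the function $(x,s) \mapsto 1_{E_{t+s}}(x)$ is a supersolution, and it lies above $u$ at $s=0$. Thus $E_s \subset E_{t+s}$.

As $t \to \infty$ these supersolutions increase to the indicator function of $\bigcup_t E_t$. By b) and c) the complement of this union is $(F,\omega_0)$-stable, and hence $(F,\omega)$-stable. It is closed and disjoint from $E_0$, so it is disjoint from $A(E_0)$. \qed

\section{Variance inequalities and the derivative in the intensity} \label{a.var}

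Let $X = (X_z)_{z\in I}$ be a finite family of independent variables, and let $G(X) \in \{0,1\}$. Suppose that $G$ is determined by an algorithm which reveals the variables one at a time, choosing each step on the basis of the values already seen. Let $\delta_z$ be the probability that $X_z$ is revealed, and let $\Var_z$ be the variance with respect to $X_z$ alone. The inequality of \cite{OSSS} reads
\begin{equation} \label{e.osss}
 \Var\, G \le \sum_{z \in I} \delta_z \, \EE \, \Var_z G .
\end{equation}
Our variables are not discrete, so we recall the proof of \cite{OSSS}, which is insensitive to this. Let $z_1,\dots,z_T$ be the revealed indices, and let $X'$ be an independent copy of $X$. Let $Y^j$ agree with $X$ on $\{ z_{j+1},\dots,z_T \}$ and with $X'$ elsewhere. Then $G(Y^0) = G(X)$ and $Y^T = X'$, so
$$
 2\,\Var\,G = \EE\,|G(X)-G(X')| \le \sum_{j} \sum_{z} \EE \big[ \, 1_{\{ T \ge j ,\ z_j = z \}} \, |G(Y^{j-1}) - G(Y^j)| \, \big] .
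$$
The event $\{ T \ge j , \ z_j=z \}$ is determined by the first $j-1$ revealed values. Given these values, $Y^{j-1}$ has the law of $X$, and $Y^j$ is obtained from it by resampling the coordinate $z$. The conditional expectation of $|G(Y^{j-1}) - G(Y^j)|$ is therefore $2\,\EE\,\Var_z G$. Summing over $j$ gives \eqref{e.osss}.

Next, let $G$ be a bounded measurable function of a Poisson process $\omega$ in a bounded set $D$, with bounded intensity $\mu$. The Poincar\'e inequality \cite[Theorem 18.7]{LP} states that
\begin{equation} \label{e.poinc}
 \Var\, G \le \int_D \EE_\mu \big[ ( G(\omega\cup\{x\}) - G(\omega) )^2 \big] \, \mu(x) \, dx .
\end{equation}
In Lemma \ref{l.var} it is applied in each cube $D_z$, conditionally on the points outside that cube. Finally, if $t \mapsto \mu_t$ is of class $C^1$ with values in $L^1(D)$, then
\begin{equation} \label{e.russo}
 \frac{d}{dt} \, \EE_{\mu_t} G = \int_D \EE_{\mu_t} \big[ G(\omega\cup\{x\}) - G(\omega) \big] \, \partial_t\mu_t(x) \, dx .
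\end{equation}
This is the Margulis--Russo formula, see \cite[Chapter 19]{LP}. It is obtained by differentiating the series
$$
 \EE_\mu G = e^{-\int_D \mu} \, \sum_{k \ge 0} \frac{1}{k!} \int_{D^k} G(\{x_1,\dots,x_k\}) \, \mu(x_1)\cdots\mu(x_k) \, dx_1 \cdots dx_k .
$$

\begin{thebibliography}{99}
\small

\bibitem{AB} M.~Aizenman and D.J.~Barsky. Sharpness of the phase transition in percolation models. {\it Comm. Math. Phys.} 108 (1987), 489--526.

\bibitem{AC} S.~Armstrong and P.~Cardaliaguet. Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions. {\it J. Eur. Math. Soc.} 20 (2018), 797--864.

\bibitem{BG} G.~Barles and C.~Georgelin. A simple proof of convergence for an approximation scheme for computing motions by mean curvature. {\it SIAM J. Numer. Anal.} 32 (1995), 484--500.

\bibitem{BSS} G.~Barles, H.M.~Soner, and P.E.~Souganidis. Front propagation and phase field theory. {\it SIAM J. Control Optim.} 31 (1993), 439--469.

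\bibitem{BDM} J.~B\'erard, B.~Dembin, and L.~Mar\^ech\'e. Sharpness for monotone absorbing interacting particle systems. arXiv:2510.11424.

\bibitem{BT} T.~Bodineau and A.~Teixeira. Interface motion in random media. {\it Comm. Math. Phys.} 334 (2015), 843--865.

\bibitem{Caf} L.A.~Caffarelli. A Harnack inequality approach to the regularity of free boundaries. Part I: Lipschitz free boundaries are $C^{1,\alpha}$. {\it Rev. Mat. Iberoamericana} 3 (1987), 139--162.

\bibitem{CM} L.A.~Caffarelli and R.~Monneau. Counter-example in three dimension and homogenization of geometric motions in two dimension. {\it Arch. Ration. Mech. Anal.} 212 (2014), 503--574.

\bibitem{CR} J.T.~Clemmer and M.O.~Robbins. Anisotropic avalanches and critical depinning of three-dimensional magnetic domain walls. {\it Phys. Rev. E} 100 (2019), 042121.

\bibitem{CDO} L.~Courte, P.~Dondl, and M.~Ortiz. A proof of Taylor scaling for curvature-driven dislocation motion through random arrays of obstacles. {\it Arch. Ration. Mech. Anal.} 244 (2022), 317--341.

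\bibitem{DDS} N.~Dirr, P.W.~Dondl, and M.~Scheutzow. Pinning of interfaces in random media. {\it Interfaces Free Bound.} 13 (2011), 411--421.

\bibitem{DY} N.~Dirr and N.K.~Yip. Pinning and de-pinning phenomena in front propagation in heterogeneous media. {\it Interfaces Free Bound.} 8 (2006), 79--109.

\bibitem{DS} P.W.~Dondl and M.~Scheutzow. Ballistic and sub-ballistic motion of interfaces in a field of random obstacles. {\it Ann. Appl. Probab.} 27 (2017), 3189--3200.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi, and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. {\it Ann. of Math.} 189 (2019), 75--99.

\bibitem{FI1} J.~Fischer and J.~Ingmanns. Quantitative homogenization of forced geometric motions through random fields of obstacles. arXiv:2603.12179.

\bibitem{FI2} J.~Fischer and J.~Ingmanns. A sufficient criterion for ballistic behavior of forced geometric motions in random environments. arXiv:2611.32724.

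\bibitem{Giga} Y.~Giga. {\it Surface Evolution Equations. A Level Set Approach.} Birkh\"auser, Basel, 2006.

\bibitem{GGIS} Y.~Giga, S.~Goto, H.~Ishii, and M.-H.~Sato. Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains. {\it Indiana Univ. Math. J.} 40 (1991), 443--470.

\bibitem{Har} I.~Hartarsky. Bootstrap percolation, probabilistic cellular automata and sharpness. {\it J. Stat. Phys.} 187 (2022), 21.

\bibitem{JR} H.~Ji and M.O.~Robbins. Percolative, self-affine, and faceted domain growth in random three-dimensional magnets. {\it Phys. Rev. B} 46 (1992), 14519.

\bibitem{LPY} G.~Last, G.~Peccati, and D.~Yogeshwaran. Phase transitions and noise sensitivity on the Poisson space via stopping sets and decision trees. arXiv:2101.07180.

\bibitem{LP} G.~Last and M.~Penrose. {\it Lectures on the Poisson Process.} Cambridge University Press, 2018.

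\bibitem{Men} M.V.~Menshikov. Coincidence of critical points in percolation problems. {\it Soviet Math. Dokl.} 33 (1986), 856--859.

\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm, and R.A.~Servedio. Every decision tree has an influential variable. In {\it 46th IEEE Symposium on Foundations of Computer Science} (2005), 31--39.

\bibitem{SRG} B.~Sapoval, M.~Rosso, and J.-F.~Gouyet. The fractal nature of a diffusion front and the relation to percolation. {\it J. Physique Lett.} 46 (1985), 149--156.

\end{thebibliography}

\end{document}
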